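# Oda's conjecture for smooth polytopes without small simplex faces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Oda's normality conjecture, in every dimension, for all smooth lattice polytopes that have no face $\ell\Delta_m$ with $\ell<m$. In particular, every ample line bundle on a smooth projective toric variety with no invariant $\mathbb P^2$ is projectively normal. The same method shows that an arbitrary lattice $d$-polytope is normal if its edges have lattice length at least $d$. The previous bound was $2d(d+1)$, and $d-2$ does not suffice. We also bound the degrees of equations and syzygies, and we prove Oda's conjecture for all pairs of ample line bundles on smooth toric threefolds.

## 1. Introduction

Let $M=\mathbb Z^d$. A pair $(P,Q)$ of lattice polytopes has the *integer decomposition property* (is *IDP*) if
$$(P\cap M)+(Q\cap M)=(P+Q)\cap M .$$
The polytope $P$ is *normal* if $(P,kP)$ is IDP for all integers $k\ge1$. It is *smooth* if the primitive edge vectors at each vertex form a lattice basis.

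Oda [O] asked whether the following hold for every smooth $P$:

- **(a)** $P$ is normal;
- **(b)** $(P,Q)$ is IDP for every lattice polytope $Q$ with the same normal fan.

Statement (b) implies (a). It says that $H^0(L)\otimes H^0(L')\to H^0(L\otimes L')$ is onto for all ample $L,L'$ on a smooth projective toric variety. A companion conjecture of Bøgvad says that the toric ideal of a smooth polytope is generated by quadrics.

### Previous results

*Dimension two.* Both statements hold [F, HNPS].

*Dimension three.* Lundman [Lu], extending [Bo], classified the smooth 3-polytopes with at most 16 lattice points and verified normality and quadratic generation for them. Statement (a) was proved for centrally symmetric 3-polytopes in [Be], and for all smooth 3-polytopes in 2026. The first proof was found by AI and communicated by Michałek. Curtis and Liu [CL] gave a shorter one, which uses the three-dimensional flatness constant.

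*Higher dimensions.* Results were known for special families, including:

- combinatorial products of simplices (Ikeda; see [CLL]);
- smooth $d$-polytopes with at most $d+3$ facets [Ro];
- polytopes cut out by classical root systems [P];
- smooth reflexive polytopes of dimension at most nine [Q].

*Long edges.* Gubeladze [G] proved that a lattice $d$-polytope is normal if its edges have lattice length at least $4d(d+1)$. Haase and Hofmann [HH] lowered this to $2d(d+1)$. Linear bounds were known for dilations: $cP$ is normal for $c\ge d-1$ [EW], and it has Green's property $N_p$ for $c\ge d-1+p$ [HSS].

### New results

Let $\Delta_m$ be the unimodular $m$-simplex. Every simplex face of a smooth polytope is lattice equivalent to some $\ell\Delta_m$ with $\ell\geq1$. Call such a face **small** if $\ell<m$.

**Theorem A.** *Let $P$ and $Q$ be smooth lattice polytopes of any dimension, with the same normal fan and without small faces. Then*
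$$P+Q=(P\cap M)+Q. \tag{1}$$
*In particular $(P,Q)$ is IDP and $P$ is normal.*

A small face contains a triangular 2-face. So (a) and (b) hold for all smooth polytopes without triangular 2-faces, whatever their edge lengths.

This covers every smooth polytope whose normal fan is a flag complex, since links in a flag complex are flag. Barycentric subdivisions are flag. Hence every projective toric variety has a projective toric resolution on which (a) and (b) hold for all ample line bundles.

**Theorem B.** *Let $P$ and $Q$ be lattice $d$-polytopes, not necessarily smooth or simple, with the same normal fan and with all edges of lattice length at least $d$. Then (1) holds. In particular $(P,Q)$ is IDP and $P$ is normal.*

For a lattice polytope $P$, let $R=\bigoplus_k\mathbb C[kP\cap M]$ and $S=\operatorname{Sym}R_1$. Property $N_p$ means that $P$ is normal and $\operatorname{Tor}^S_q(R,\mathbb C)_k=0$ for $1\le q\le p$ and $k\ge q+2$.

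**Theorem C.** *Let $r\geq1$ be an integer and $P$ a lattice $d$-polytope. Assume one of the following:*

- *$P$ is smooth, and each face $\ell\Delta_m$ with $m\ge1$ has $\ell\ge rm$;*
- *all edges of $P$ have lattice length at least $rd$.*

*Then*
$$\operatorname{Tor}^S_p(R,\mathbb C)_k=0\qquad\text{for all }p\ge1\text{ and }k\ge(p+1)(1+1/r).$$
*Thus the toric ideal is generated in degree at most three if $r=1$, and by quadrics if $r\ge2$. In general $P$ has property $N_{r-1}$.*

For example, let $X$ be a smooth projective toric variety with no invariant $\mathbb P^2$. A line bundle of degree at least $p+1$ on all invariant curves of $X$ then satisfies $N_p$, whatever the dimension of $X$.

In dimension three we can also handle small faces. This strengthens the 2026 theorem from (a) to (b), with an independent proof.

**Theorem D.** *Any two smooth lattice 3-polytopes with the same normal fan form an IDP pair.*

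We do not prove Oda's conjecture in full. The remaining cases have dimension at least four and a small face. We also do not treat its version for an ample and a nef bundle, or the existence of quadratic Gröbner bases.

Identities like (1) are instances of Gubeladze's *convex normality* [G, HH]. Lattice parallelepipeds are used to prove normality in [G] and [Be]. The new point here is that they can be *averaged* (Theorem 2.1), so they are needed only at the vertices.

## 2. Averages of lattice parallelepipeds

For a finite set $B$ of vectors, write
$$\Pi(B)=\sum_{e\in B}[0,e],\qquad s(B)=\sum_{e\in B}e .$$
Then $s(B)-\Pi(B)=\Pi(B)$.

**Theorem 2.1.** *Let each of $B_1,\dots,B_k\subset\mathbb Z^n$ consist of $n$ linearly independent vectors. Let $\lambda_j\ge0$ with $\sum\lambda_j=1$. Then for every $t\in\mathbb R^n$, the set*
$$Z=t+\sum_{j=1}^k\lambda_j\Pi(B_j)$$
*contains a point of $\mathbb Z^n$.*

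We create a singularity at the identity of the torus and apply a vanishing theorem. Ambro and Ito [AI] use this strategy, with Seshadri constants, to prove a flatness theorem.

We need three standard facts about the multiplier ideal $\mathcal J(E)$ of an effective $\mathbb Q$-divisor $E$ on a smooth complex projective $n$-fold $X$.

1. If locally $E=\sum\mu_j\operatorname{div}f_j$ with $f_j$ regular, then $\mathcal J(E)$ is trivial wherever $\prod|f_j|^{-2\mu_j}$ is locally integrable [La, §9.3.D].
2. If $\operatorname{mult}_xE\ge n$, then $\mathcal J(E)$ is nontrivial at $x$ [La, Proposition 9.3.2].
3. (Nadel vanishing.) If $L$ is an integral divisor and $L-E$ is ample, then $H^1(X,\mathcal O(K_X+L)\otimes\mathcal J(E))=0$ [La, Theorem 9.4.8].

*Proof.* The case $n=0$ is trivial, so let $n\geq1$. Suppose $Z\cap\mathbb Z^n=\emptyset$. Choose a rational polytope $K$ with $Z\subset\operatorname{int}K$ and $K\cap\mathbb Z^n=\emptyset$. After a small perturbation, we may assume that $t$ and the $\lambda_j$ are rational.

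**Step 1: a divisor on the torus.** Let $T=(\mathbb C^*)^n$, with characters $\chi^e$. Let $B_0$ consist of the standard basis vectors and the negative of their sum. For $0\le j\le k$, put
$$f_j=\prod_{e\in B_j}(\chi^e-1).$$
The exponents of $f_j$ lie in $\Pi(B_j)$. At the identity $1\in T$, the function $f_0$ has order $n+1$ and every other $f_j$ has order $n$.

Linearly independent characters have linearly independent differentials everywhere on $T$. So $\operatorname{div}f_j$ is reduced with normal crossings on $T$ for $j\ge1$. Any $n$ vectors of $B_0$ form a lattice basis, so at most $n-1$ factors of $f_0$ vanish at any point other than $1$. Hence $\operatorname{div}f_0$ is reduced with normal crossings on $T\setminus\{1\}$.

For a small rational $\varepsilon>0$, put
$$\mu_0=n\varepsilon,\qquad \mu_j=(1-(n+1)\varepsilon)\lambda_j\quad(j\ge1).$$
Then
$$\sum_{j\ge0}\mu_j=1-\varepsilon,\qquad \sum_{j\ge0}\mu_j\operatorname{ord}_1f_j=n,\qquad Z':=t+\sum_{j\ge0}\mu_j\Pi(B_j)\subset\operatorname{int}K. \tag{2}$$
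The weighted inequality of arithmetic and geometric means gives
$$\prod_{j\ge0}|f_j|^{-2\mu_j}\le\sum_{j\ge0}\frac{\mu_j}{1-\varepsilon}\,|f_j|^{-2(1-\varepsilon)}. \tag{3}$$
By the normal crossing property, the right side is locally integrable on $T\setminus\{1\}$.

**Step 2: compactification.** Let $X$ be a smooth projective toric variety whose fan refines the normal fan of $K$. Let $u_i$ be its primitive ray generators and $D_i$ the corresponding divisors. With $h_i=-\min_Ku_i$, we have
$$K=\{x:u_i(x)\ge-h_i\text{ for all }i\}.$$
The $\mathbb Q$-divisor
$$G=\sum_iu_i(t)D_i+\sum_{j\ge0}\mu_j\operatorname{div}_Xf_j$$
is $\mathbb Q$-linearly trivial. Its coefficient along $D_i$ is at least $\min_{Z'}u_i$, which exceeds $-h_i$ by (2).

Put $L=\sum\lceil h_i\rceil D_i$. Then $G+L$ is effective, with positive coefficient along every $D_i$. Choose an invariant ample $\mathbb Q$-divisor $A$ so small that $E=G+L-A$ is effective. The divisor $L-E\sim_{\mathbb Q}A$ is ample.

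**Step 3: vanishing.** Let $W\subset X$ be the subscheme defined by $\mathcal J(E)$. By (2), (3) and facts 1 and 2, the identity is an isolated point of $W$. Therefore $H^0(W,\mathcal O_W(K_X+L))\ne0$. By Nadel vanishing, $H^0(X,\mathcal O(K_X+L))$ surjects onto this space, so it is nonzero.

Since $K_X=-\sum D_i$, there is $m\in\mathbb Z^n$ with
$$u_i(m)\ge1-\lceil h_i\rceil>-h_i\quad\text{for all }i.$$
Thus $m\in K$, a contradiction. ∎

## 3. The box property

From now on polytopes are full-dimensional and have rational normal fans. Their vertices need not be lattice points unless we say so. The *edge vectors* at a vertex are the primitive lattice vectors along the edges leaving it.

**Definition.** A polytope $P$ has the **box property** if $v+s(B)\in P$ for every vertex $v$ and every linearly independent set $B$ of edge vectors at $v$.

Applying this to the subsets of $B$ gives $v+\Pi(B)\subset P$. The property passes from $P$ to $cP$ for real $c\ge1$, because $P-v\subset cP-cv$.

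**Theorem 3.1.** *Let $P$ and $Q$ have the same normal fan and the box property, and let $P$ be a lattice polytope. Then $P+Q=(P\cap M)+Q$.*

*Proof.* For a face $F$ of $P$, let $F'$ be the corresponding face of $Q$. The faces of $P+Q$ are the sums $F+F'$. Corresponding vertices $v$ and $v'$ have the same edge vectors.

Call $(v,B)$ *adapted to $F$* if $v$ is a vertex of $F$, and $B$ is a linearly independent set of edge vectors of $P$ at $v$ that contains a basis $B^F$ of the direction space of $F$. Define
$$A_F=\operatorname{conv}\{v+v'+s(B):(v,B)\text{ adapted to }F\}.$$

**Step 1: $A_F\subset(F\cap M)+Q$.** Let $z=\sum\lambda_j(v_j+v_j'+s(B_j))$ be a convex combination with each $(v_j,B_j)$ adapted to $F$. By the box property of $P$,
$$\sum\lambda_j\bigl(v_j+\Pi(B_j^F)\bigr)\subset F .$$
As $F$ is a lattice polytope, we can apply Theorem 2.1 in its affine span. We obtain a lattice point $y=\sum\lambda_j(v_j+p_j)\in F$ with $p_j\in\Pi(B_j^F)$. Since $s(B_j)-p_j\in\Pi(B_j)$, the box property of $Q$ gives
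$$z-y=\sum\lambda_j\bigl(v_j'+s(B_j)-p_j\bigr)\in Q .$$

**Step 2: the sets $A_F$ cover $P+Q$.** Let $c=\{F_1\subsetneq\dots\subsetneq F_k\}$ be a nonempty chain of nonempty faces of $P$, where $P$ itself is allowed. Choose a vertex $v$ of $F_1$. The edge vectors of $F_i$ at $v$ span the direction space of $F_i$. We can therefore choose nested bases $B_1\subset\dots\subset B_k$ of these spaces, consisting of such edge vectors.

Put $g(c)=v+v'+s(B_k)$. Then
$$g(c)\in F_k+F_k'\qquad\text{and}\qquad g(c)\in A_F\ \text{ for every }F\in c. \tag{4}$$

The vertices of the second barycentric subdivision of $P+Q$ are indexed by the chains $c$. Its simplices are the nested sequences $c_0\subsetneq\dots\subsetneq c_q$. Let $\varphi:P+Q\to P+Q$ send the vertex $c$ to $g(c)$ and be affine on each simplex.

By the first part of (4), $\varphi$ maps each face of $P+Q$ into itself. Its restriction to the boundary is thus homotopic to the identity within the boundary, by the straight-line homotopy. If $\varphi$ missed an interior point, the identity of the boundary sphere would be null-homotopic. The image is closed, so $\varphi$ is surjective.

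Now take a simplex $c_0\subsetneq\dots\subsetneq c_q$ and any $F\in c_0$. By the second part of (4), all its vertices map into the convex set $A_F$, and hence so does the whole simplex. Therefore $P+Q=\bigcup_FA_F$. ∎

If $Q$ is also a lattice polytope, restricting (1) to lattice points shows that $(P,Q)$ is IDP. Taking $Q=kP$ shows that **every lattice polytope with the box property is normal**.

**Lemma 3.2.** *A $d$-polytope whose edges have lattice length at least $d$ has the box property.*

*Proof.* We have $|B|\le d$ and $v+de\in P$ for $e\in B$. So
$$v+s(B)=\Bigl(1-\frac{|B|}{d}\Bigr)v+\frac1d\sum_{e\in B}(v+de)\in P. \qquad∎$$

Theorem B follows.

**Sharpness.** The following example is from [EW]. For $d\ge3$, let
$$P=(d-2)\operatorname{conv}\bigl(0,e_1,\dots,e_{d-1},(1,\dots,1,d-1)\bigr).$$
All its edges have length $d-2$. Its lattice points have nonnegative last coordinate, never equal to $1$, while $(1,\dots,1)\in2P$. So $P$ is not normal, and the bound in Theorem B is optimal up to at most one.

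## 4. Smooth polytopes

Let $P=\{x:u_i(x)+h_i\ge0\}$ be a rational polytope with smooth normal fan, where the $u_i$ are the primitive inner facet normals. Let $X$ be its toric variety and $L=\sum h_iD_i$ the corresponding ample $\mathbb Q$-divisor. We use the following standard facts [CLS, Chapter 6].

- Edges of $P$ correspond to invariant curves $C$, and the lattice length of an edge is $L\cdot C$.
- These curves generate the cone of curves. So nefness can be tested on those that span extremal rays.
- If $\sum b_iD_i$ is nef and $\sigma$ is a maximal cone, then the solution of $u_i(x)+b_i=0$ for $u_i\in\sigma$ satisfies $u_i(x)+b_i\ge0$ for all $i$.

The next lemma is the smooth case of Reid's description of extremal rays [Re]. We include a proof.

**Lemma 4.1.** *Let the invariant curve $C$ span an extremal ray. Put $I=\{i:D_i\cdot C>0\}$ and $m=|I|-1$. Then:*

1. *$D_i\cdot C=1$ for all $i\in I$;*
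2. *$C$ corresponds to an edge of an $m$-dimensional simplex face of $P$, whose facets are cut out by the facets indexed by $I$;*
3. *no point of $P$ lies on all the facets indexed by $I$.*

*Proof.* Let $v$ be an endpoint of the edge. Number the facets through $v$ as $1,\dots,d$, with dual edge vectors $e_1,\dots,e_d$. Arrange that the edge has direction $e_1$ and ends on facet $0$. Then $D_0\cdot C=D_1\cdot C=1$, and $D_i\cdot C=0$ for $i\notin\{0,\dots,d\}$.

Suppose $i\in I$ and $2\le i\le d$. The 2-face spanned by $e_1,e_i$ gives a smooth toric surface $Y$ with $D_i|_Y=C$. On $Y$ we have $C^2>0$, so $C$ is big. Hence, for each invariant curve $C'\subset Y$, the class $C-\varepsilon C'$ is effective for small $\varepsilon>0$.

By extremality, $C'$ is numerically a positive multiple of $C$ on $X$. Thus $D_i\cdot C'>0$, and $C'$ meets $C$. A polygon in which one edge meets all the others is a triangle. So $Y=\mathbb P^2$, $D_i\cdot C=1$, and the edge in direction $e_i$ also ends on facet $0$.

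Now consider the $m$-face spanned at $v$ by the $e_i$ with $i\in I\setminus\{0\}$. All its edges at $v$ end on facet $0$, so it is a simplex. This proves 1 and 2.

Finally, $\sum_i(D_i\cdot C)(u_i(x)+h_i)=L\cdot C>0$ for every $x$. For $x\in P$, the terms with $i\notin I$ are nonpositive. This proves 3. ∎

**Proposition 4.2.** *Suppose every $m$-dimensional simplex face of $P$, for $m\ge1$, has edges of lattice length at least $m$. Then $P$ has the box property.*

*Proof.* Let $J$ be a set of facets through a vertex $v$, and let $e_j$, $j\in J$, be the dual edge vectors at $v$. For $C$, $I$ and $m$ as in Lemma 4.1, we have $|I\cap J|\le m$ by part 3. Parts 1 and 2 then give
$$\Bigl(L-\sum_{j\in J}D_j\Bigr)\cdot C\ \ge\ L\cdot C-|I\cap J|\ \ge\ 0. \tag{5}$$
So $L-\sum_{j\in J}D_j$ is nef. Its polytope therefore contains $v+\sum_{j\in J}e_j$, and that polytope is contained in $P$. ∎

Estimates of the form (5) also appear in Mustață's work on Fujita's conjecture [M].

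*Proof of Theorem A.* Both polytopes have the box property by Proposition 4.2. Apply Theorem 3.1. ∎

**Sharpness.** For a smooth lattice polytope $P$, the identity $2P=(P\cap M)+P$ holds *if and only if* $P$ has no small face. Indeed, the identity passes to faces. Write $\ell\Delta_m=\{x\in\mathbb R_{\ge0}^{m+1}:\sum x_i=\ell\}$ with $\ell<m$. The point
$$z=(\ell-1,0,\dots,0)+\tfrac{\ell+1}{m+1}(1,\dots,1)\in2\ell\Delta_m$$
has $\sum\lfloor z_i\rfloor=\ell-1$. So it dominates no lattice point of $\ell\Delta_m$.

## 5. Equations and syzygies

*Proof of Theorem C.* By Lemma 3.2 or Proposition 4.2, the polytope $\frac1rP$ has the box property. In particular $P$ is normal.

Let $\mathcal C\subset\mathbb R^{d+1}$ be the cone over $P\times\{1\}$, graded by the last coordinate. Put $\mathcal A=(P\cap M)\times\{1\}$, and write $a\le b$ when $b-a\in\mathcal C$. Theorem 3.1, applied to $Q=cP$ for real $c\ge1/r$, gives
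$$N(w):=\{y\in\mathcal A:y\le w\}\ne\emptyset\qquad\text{whenever }w\in\mathcal C,\ \deg w\ge1+1/r. \tag{6}$$

Fix $p\ge1$ and a lattice point $z\in\mathcal C$ of degree $k\ge(p+1)(1+1/r)$. We show that $\operatorname{Tor}^S_p(R,\mathbb C)$ vanishes in multidegree $z$.

**Step 1: a coloured complex.** Let $\Gamma$ be the simplicial complex whose faces are the sets
$$\tau=\{(i,y_i):i\in I\},\qquad I\subset\{0,\dots,p\},\quad y_i\in\mathcal A,\quad\sum_{i\in I}y_i\le z .$$
Consider the nonempty convex polytope
$$W=\Bigl\{(w_0,\dots,w_p)\in\mathcal C^{p+1}:\ \sum w_i=z,\ \ \deg w_i=\tfrac{k}{p+1}\text{ for all }i\Bigr\}.$$
For a face $\tau$, put $W_\tau=\{w\in W:y_i\le w_i\text{ for }i\in I\}$. This set is convex. It is also nonempty: start from $w_i=y_i$ for $i\in I$ and $w_i=0$ otherwise, and distribute nonnegative multiples of $z-\sum y_i$ to equalize the degrees.

Form the compact polyhedron
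$$\Omega=\bigcup_\tau|\tau|\times W_\tau\subset|\Gamma|\times W .$$
Its fibre over a relative interior point of $|\tau|$ is $W_\tau$, which is contractible. Its fibre over $w\in W$ is the join $N(w_0)*\dots*N(w_p)$. By (6), this is a join of $p+1$ nonempty finite sets, so its reduced cohomology vanishes in degrees below $p$.

We use the Vietoris–Begle theorem [S, Theorem 6.9.15]. It says that a continuous surjection of compact Hausdorff spaces whose fibres have no reduced Čech cohomology below degree $p$ induces isomorphisms on cohomology below degree $p$. Applying it to both projections of $\Omega$ gives $\widetilde H^{p-1}(\Gamma;\mathbb C)=\widetilde H^{p-1}(W;\mathbb C)=0$. Hence
$$\widetilde H_{p-1}(\Gamma;\mathbb C)=0. \tag{7}$$

**Step 2: comparison with the Koszul complex.** The group $\operatorname{Tor}^S_p(R,\mathbb C)_z$ is the $p$-th homology of the complex $K_q=(\bigwedge^qR_1\otimes R)_z$. The space $K_q$ is spanned by the symbols $y_1\wedge\dots\wedge y_q$ with $y_j\in\mathcal A$ and $\sum y_j\le z$. The differential is the alternating sum of deletions.

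Forgetting colours defines a chain map $\pi:\widetilde C_{q-1}(\Gamma;\mathbb C)\to K_q$. For $q\le p+1$, let $\iota(y_1\wedge\dots\wedge y_q)$ be the average of the oriented simplices
$$\bigl[(i_1,y_1),\dots,(i_q,y_q)\bigr]$$
over all sequences of distinct colours $i_1,\dots,i_q$. This expression is alternating in the $y_j$. The map $\iota$ commutes with the differentials, and $\pi\iota=\mathrm{id}$.

If $\alpha\in K_p$ is a cycle, then $\iota\alpha=\partial\beta$ for some $\beta$, by (7). So $\alpha=\partial\pi\beta$ is a boundary. This proves the vanishing.

For $p=1$, the vanishing range is $k\ge4$ when $r=1$, and it includes all $k\ge3$ when $r\ge2$. For $p\le r-1$, it includes all $k\ge p+2$. ∎

## 6. Dimension three

*Proof of Theorem D.* Let $P,Q$ be smooth lattice 3-polytopes with the same normal fan. If they have at most five facets, they are combinatorial products of simplices, and (b) is known for those (Ikeda; see [CLL, Theorem 1.5]). So assume they have at least six facets.

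We identify the faces of $P$, $Q$ and $P+Q$ through the fan. Call a facet *special* if it is a unimodular triangle in $P$ or in $Q$.

**Step 1: the shape near a special facet.** Let $F$ be special and let $v$ be a vertex of $F$. In either polytope, choose lattice coordinates in which $v=0$, the edge vectors at $v$ are $e_1,e_2,e_3$, and $F\subset\{x_3=0\}$. The facets adjacent to $F$ are $\{x_1=0\}$, $\{x_2=0\}$ and a facet $G$ with inequality
$$x_1+x_2\le\ell+ax_3 .$$
Here $\ell\ge1$, and the integer $a$ depends only on the fan.

If $a\le0$, the lattice points of the polytope with $\ell=1$ lie on three lines. That polytope then has at most six vertices, hence at most five facets. So $a\ge1$.

The edges leaving $F$ have directions $(0,0,1)$, $(a,0,1)$ and $(0,a,1)$. Therefore
$$\text{the slice }x_3=1\text{ is }(\ell+a)\Delta_2\times\{1\},\qquad \ell+a\ge2. \tag{8}$$

**Step 2: parallelepipeds at the vertices.**

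*Claim. For each vertex $v$ of $P$, there is a lattice basis $B_v$ with $v+\Pi(B_v)\subset P$ and $v'+\Pi(B_v)\subset Q$. It is either the set of edge vectors at $v$, or $\{e_1+e_3,e_2,e_3\}$ in coordinates as in Step 1.*

The basis will depend only on the fan and on which facets are special. So it suffices to check the inclusion in $P$.

*Case 1: $v$ lies on a special facet $F$.* The edge in direction $e_3$ ends at a vertex $w$, on a facet $H$ with inequality
$$x_3\le\rho(x_1,x_2):=b+c_1x_1+c_2x_2 .$$
The integers $c_i$ depend only on the fan. Order the coordinates so that $c_1\ge c_2$, and take $B_v=\{e_1+e_3,e_2,e_3\}$.

By (8), $\rho\ge1$ on $(\ell+a)\Delta_2$. The point $(1,1)$ lies in the interior of this triangle or in the relative interior of its hypotenuse. If $\rho(1,1)=1$, then $\rho=1$ on the hypotenuse. All three edges leaving $F$ would then end on $H$, and $P$ would have five facets. Hence $\rho(1,1)\ge2$.

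Also $\rho(1,0)\ge2$. If $c_2\le0$, this follows from $\rho(1,0)\ge\rho(1,1)$. Otherwise it follows from $b,c_1\ge1$.

The edge vectors at $v$ and $w$ show that $P$ contains the whole segment $0\le x_3\le\rho$ over each of $(0,0)$, $(1,0)$ and $(0,1)$. By (8), it contains $(1,1,1)$. So every vertex of $\Pi(B_v)$ lies in $P$, except possibly $(1,1,2)$.

If $H$ is not a unimodular triangle in $P$, then Proposition 4.2, applied to $H$, gives $(1,1,\rho(1,1))\in P$. Hence $(1,1,2)\in P$.

Suppose instead that $H$ is a unimodular triangle in $P$. Put $x_4=\rho-x_3$ and apply Step 1 at $w$, in the coordinates $x_1,x_2,x_4$. There is a facet $G'$ with inequality
$$x_1+x_2\le1+a'x_4,\qquad a'\ge1,$$
and the slice $x_4=1$ lies over exactly $(1+a')\Delta_2$. In particular $(1,1,\rho(1,1)-1)\in P$. It remains to rule out $\rho(1,1)=2$.

Assume $\rho(1,1)=2$. Lattice points of $P$ with $x_1+x_2\ge2$ have $x_4\ge1$. Applied to $(2,0,1)$ and $(0,2,1)$, this gives $\rho(2,0),\rho(0,2)\ge2$. Their average is $2$, so both equal $2$. Thus $c_1=c_2=:c$ and $b+2c=2$, which forces $c\le0$. It follows that $x_3+x_4\le2$ whenever $x_1+x_2\ge2$.

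The point $q=(\ell+a,0,1)\in G$ therefore has $x_4=1$, which gives $\ell+a\le1+a'$. The point of $P$ with $(x_1,x_2,x_4)=(1+a',0,1)$ has $x_3\le1$, which gives $1+a'\le\ell+a$. So $q$ lies on $\{x_2=0\}$, $G$ and $G'$. The primitive inner normals of these facets are
$$(0,1,0),\qquad(-1,-1,a),\qquad(a'c-1,\ a'c-1,\ -a').$$
Their determinant has absolute value $a+a'-aa'c\ge2$. This contradicts smoothness.

*Case 2: the vertex lies on no special facet, but is adjacent to a vertex of one.* It is then the vertex $w$ of Case 1, and $H$ is not special. Take its edge vectors. The parallelepiped is
$$\{0\le x_1,x_2\le1,\ \ \rho-1\le x_3\le\rho\}.$$
We showed that $P$ contains $0\le x_3\le\rho$ over $(0,0)$, $(1,0)$ and $(0,1)$, where $\rho\ge1$. It also contains $1\le x_3\le\rho$ over $(1,1)$, where $\rho\ge2$. So $P$ contains the parallelepiped.

*Case 3: all other vertices.* Take the edge vectors at $v$. As in Proposition 4.2, it suffices to check (5) for each set $J$ of facets through $v$. Since $P$ is not a simplex, (5) can fail only if $m=2$, $L\cdot C=1$ and $|I\cap J|=2$.

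In that situation $I$ consists of the three neighbours of a special facet. Any two of them meet exactly in an edge leaving that facet. So $v$ lies on such an edge and belongs to Case 1 or Case 2. This proves the claim.

**Step 3: decomposition.** Let $z\in(P+Q)\cap M$. If $z$ lies on a facet, it decomposes by the two-dimensional case [F].

Suppose $z$ has lattice height $1$ over a special facet, whose sizes in $P$ and $Q$ are $\ell$ and $\ell'$. Then $z\in(\ell+\ell'+a)\Delta_2\times\{1\}$. So it is the sum of a lattice point of $\ell\Delta_2\times\{0\}\subset P$ and a lattice point of $(\ell'+a)\Delta_2\times\{1\}$, which lies in $Q$ by (8).

We may therefore assume that $z$ has height at least $1$ over all facets of $P+Q$, and at least $2$ over the special ones.

Put $g_v=v+v'+s(B_v)$. Its heights over the three facets through $v+v'$ are $(1,1,1)$ or $(1,1,2)$, where the $2$ occurs at a special facet. So $z-g_v$ lies in the cone spanned by the edge vectors at $v$.

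Given a linear functional $\xi$, choose a vertex $v$ minimizing $\xi$ on $P$. Then $\xi(g_v)\le\xi(z)$. Hence no hyperplane strictly separates $z$ from all the $g_v$, and $z=\sum\lambda_vg_v$ is a convex combination of them.

By Theorem 2.1, there is a lattice point
$$y\in\sum\lambda_v\bigl(v+\Pi(B_v)\bigr)\subset P .$$
Then $z-y$ is a lattice point of $\sum\lambda_v\bigl(v'+\Pi(B_v)\bigr)\subset Q$. ∎
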